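\documentclass[11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\roman*),topsep=2pt,itemsep=0pt,parsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NL}{\mathsf{NL}}

\title{Even Directed Cycles and Two Disjoint Alternating Paths in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
P\'olya's permanent problem asks which $0/1$-matrices can be signed so that their permanent becomes a determinant. It is equivalent to deciding whether a digraph has a directed cycle of even length, and it underlies the Two Paths Theorem for bipartite graphs with perfect matchings. Its solution by McCuaig and by Robertson, Seymour, and Thomas yields a cubic algorithm.
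We give a deterministic algorithm that decides the even directed cycle problem in linear time. Given one perfect matching, the same bound holds for P\'olya's problem, for computing all braces of a bipartite graph, and for deciding whether two pairs of terminals can be joined by disjoint paths whose union is conformal. We also show that the even directed cycle problem is $\NL$-complete.
\end{abstract}

\section{Introduction}\label{sec:intro}

Planarity enters graph minor theory twice. Planar graphs are the basic pieces of its structure theorems, and by the Two Paths Theorem they explain when two pairs of vertices cannot be joined by disjoint paths. The algorithmic side of the theory profits from the fact that planarity can be tested in linear time \cite{HT74}.

In digraphs the problem of two disjoint paths is NP-complete \cite{FHW80}. Giannopoulou and Wiederrecht \cite{GW21} showed that a Two Paths Theorem becomes available again if one reads a digraph as a bipartite graph with a perfect matching and allows the matching to change. In their theorem the part of the planar graphs is played by the \emph{Pfaffian} graphs, and their algorithm is a reduction to recognising these. It is natural to ask whether this matching theoretic planarity test can be as fast as the ordinary one.

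The recognition problem has a long history of its own. It goes back to a question of P\'olya from 1913, and it is equivalent to recognising sign-nonsingular matrices and to detecting a directed cycle of even length; see \cite{VY89,McC04}. No polynomial algorithm was known until the work of McCuaig \cite{McC04} and of Robertson, Seymour, and Thomas \cite{RST99}, whose algorithm takes time $\OO(n^3)$. In this paper we bring this down to linear time. We begin with the definitions and the structure theorem on which everything rests.

Let $B$ be a bipartite graph with colour classes $V_1,V_2$. A subgraph $H$ is \emph{conformal} if $B-V(H)$ has a perfect matching. A connected graph is \emph{matching covered} if each of its edges lies in a perfect matching. If, moreover, $B$ has at least four vertices and any two disjoint edges lie in a common perfect matching, then $B$ is a \emph{brace}. An edge cut is \emph{tight} if it meets every perfect matching in exactly one edge. Its two \emph{contractions} are obtained by identifying one of the shores into a single vertex. Contracting tight cuts for as long as both shores have more than one vertex turns a bipartite matching covered graph into a list of braces. Up to parallel edges, this list does not depend on the choices made \cite{Lov87}.

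An assignment of signs $\pm1$ to the edges of $B$ is \emph{Pfaffian} if all perfect matchings contribute with the same sign to the determinant of the signed biadjacency matrix. Equivalently, the signs on every conformal cycle of length $2\ell$ have product $(-1)^{\ell+1}$. A graph with such a signing is called \emph{Pfaffian}. Planar graphs are Pfaffian \cite{Kas67}, and so are conformal subgraphs of Pfaffian graphs.

A \emph{labelling} of a digraph $D$ is a map $\sigma\colon E(D)\to\mathbb{Z}_2$. A directed cycle is \emph{even} or \emph{odd} according to the sum of its labels. We call $\sigma$ \emph{odd} if all directed cycles are odd, and $D$ \emph{noneven} if it has an odd labelling. Two labellings are \emph{equivalent} if there is $p\colon V(D)\to\mathbb{Z}_2$ such that they differ by $p(u)+p(v)$ on every arc $(u,v)$. Equivalent labellings have the same even cycles.

The \emph{split} of $D$ is the bipartite graph with vertices $u^+\in V_1$ and $u^-\in V_2$ for $u\in V(D)$, a perfect matching consisting of the edges $u^+u^-$, and an edge $u^+v^-$ for each arc $(u,v)$. Every bipartite graph $B$ with a perfect matching $M$ is the split of a digraph $D(B,M)$. Give the edges of $M$ the sign $+1$, and give the edge of an arc $e$ the sign $-(-1)^{\sigma(e)}$. Exchanging $M$ along a directed cycle $C$ then multiplies its term in the determinant by $-(-1)^{\sigma(C)}$. So this signing is Pfaffian if and only if $\sigma$ is odd. Since rows can be multiplied by $-1$, it follows that $B$ is Pfaffian if and only if $D(B,M)$ is noneven.

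\paragraph{Notational Conventions}
We write $n$ and $m$ for the numbers of vertices and of edges or arcs of the input. All algorithms are deterministic, and running times refer to the word RAM. Loops and parallel arcs do not affect whether a digraph is noneven, and we discard those created by identifying vertices. For a vertex set $Y$ we denote by $N(Y)$ the set of its neighbours outside $Y$. A \emph{separation} is a pair $(A,A')$ of sets covering the vertex set with no edge between its two \emph{interiors} $A\setminus A'$ and $A'\setminus A$. Its \emph{order} is $|A\cap A'|$. We identify components with their vertex sets.

A \emph{quad} of $B$ is a set $X$ consisting of two vertices from each colour class. We write $C_X$ for the $4$-cycle on $X$ that alternates between the classes, whether or not its edges belong to $B$. A quad $X$ is a \emph{trisector} if $B-X$ has at least three components. We need the following part of the structure theorem for Pfaffian braces.

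\begin{theorem}[\cite{McC04,RST99}]\label{thm:rst}
Every Pfaffian brace is planar, is isomorphic to the Heawood graph, or has a trisector.
\end{theorem}

The Heawood graph has $14$ vertices and no $4$-cycle.

\subsection{A Linear Time Test for Even Cycles}

Our main result is the following. The usual even directed cycle problem is the case where all labels are $1$.

\begin{theorem}\label{thm:main}
There is an algorithm that decides in time $\OO(n+m)$ whether a digraph with a labelling has an even directed cycle. In the same time it computes an odd labelling of the digraph, or reports that there is none.
\end{theorem}

By the correspondence above, this solves P\'olya's problem and recognises sign-nonsingular matrices.

\begin{corollary}\label{cor:polya}
Given a bipartite graph $B$ together with a perfect matching, one can in time $\OO(m)$ compute a Pfaffian signing of $B$ or report that there is none, and decide whether a given signing is Pfaffian.
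\end{corollary}

If no perfect matching is given, one can be found in time $m^{1+o(1)}$ \cite{BCK23}. This step cannot be avoided, because the disjoint union of $B$ and $K_{3,3}$ is Pfaffian exactly when $B$ has no perfect matching.

Next we turn to disjoint paths. Let $s_1,s_2\in V_1$ and $t_1,t_2\in V_2$ be distinct \emph{terminals}. A \emph{linkage} is a pair of disjoint paths $P_1,P_2$ where $P_i$ joins $s_i$ and $t_i$. The \emph{$2$-Matching Linkage Problem} ($2$-MLP) of \cite{GW21} asks for a linkage and a perfect matching of $B$ that matches all inner vertices of the two paths along these paths. The algorithm in \cite{GW21} runs through the ways to match the terminals. For each of them it decides in time $\OO(n^3)$ whether a subgraph has a conformal linkage.

\begin{theorem}\label{thm:paths}
Given a bipartite graph with a perfect matching and four terminals, one can decide in time $\OO(m)$ whether there is a linkage $P_1,P_2$ such that $P_1\cup P_2$ is conformal. Moreover, $2$-MLP can be decided in time $\OO(dm)$, where $d$ is the product of the degrees of the terminals.
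\end{theorem}

Our method also determines the complexity class of the even cycle problem.

\begin{theorem}\label{thm:nl}
Deciding whether a digraph has a directed cycle of even length is $\NL$-complete. In particular, the problem lies in $\mathsf{NC}^2$.
\end{theorem}

\paragraph{Earlier work}
The algorithm of \cite{RST99} first computes the braces, in time $\OO(nm)$, and then cuts each brace along its trisectors. Hegde's algorithm for separators of size three that leave three components \cite{Heg06} was motivated by the second step. Hua, Li, Park, and Saranurak \cite{HLPS24} list minimum separators of this kind in randomised near-linear time. To our knowledge, no bound below $\OO(nm)$ was known for the even cycle problem. Algebraic methods give randomised polynomial algorithms for a shortest even cycle \cite{BHK22} and for recognising non-bipartite Pfaffian graphs \cite{PS26}.

We keep the outline of \cite{RST99} and replace each of its steps, using several ideas from elsewhere. The digraphs that we derive from a dominator tree are close to the derived graphs of \cite{BGK08} and to the two levels of auxiliary graphs with which Georgiadis, Italiano, Laura, and Parotsidis \cite{GILP18} compute $2$-connected blocks. Our search for trisectors rests on Korhonen's algorithm for lean tree decompositions \cite{Kor25}. Testing a labelling on a basis of directed cycles is an idea of Vazirani and Yannakakis \cite{VY89}. The gadget behind Theorem~\ref{thm:paths} is taken from \cite{GW21}.

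\paragraph{Organisation of the Paper and Proof of Theorem~\ref{thm:main}}
The proof consists of three independent parts. In Section~\ref{sec:braces} we show that three rounds of simultaneous contractions produce all braces, however deeply the tight cuts are nested.

\begin{proposition}\label{prop:braces}
Given a strongly connected digraph $D$ with at least two vertices, one can compute the braces of its split in time $\OO(m)$. In particular, their total size is $\OO(m)$. The digraph $D$ is noneven if and only if all these braces are Pfaffian.
\end{proposition}

Section~\ref{sec:trisectors} shows that a trisector of a Pfaffian brace cannot cross a separation of order at most four, unless one side of the separation is tiny. In Section~\ref{sec:recognise} we use this to read all trisectors off a lean tree decomposition, which leads to the second part.

\begin{proposition}\label{prop:pfaffian}
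One can decide in time $\OO(m)$ whether a given brace is Pfaffian.
\end{proposition}

The third part is proved in Section~\ref{sec:labellings}.

\begin{proposition}\label{prop:labelling}
Given a strongly connected digraph $D$ without loops, one can compute in time $\OO(n+m)$ a labelling $\sigma^*$ such that every odd labelling of $D$ is equivalent to $\sigma^*$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Loops are handled directly, and every directed cycle lies in a strong component. So we may assume that $D$ is strongly connected, has no loops, and has at least two vertices. By Propositions~\ref{prop:braces} and~\ref{prop:pfaffian} we can decide in linear time whether $D$ is noneven. If it is not, then every labelling has an even cycle.

If it is, then the labelling $\sigma^*$ from Proposition~\ref{prop:labelling} is odd, and the given labelling is odd if and only if it is equivalent to $\sigma^*$. To test this, we compute the function $p$ along a spanning tree and check it on the remaining arcs.
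\end{proof}

Theorems~\ref{thm:paths} and~\ref{thm:nl} are proved in Sections~\ref{sec:paths} and~\ref{sec:nl}.

\section{Braces through Dominator Trees}\label{sec:braces}

In this section we prove Proposition~\ref{prop:braces}. Recall that a digraph is strongly connected if and only if its split is matching covered. We use two further standard results.

\begin{theorem}[see \cite{Plu86,RST99}]\label{thm:brace}
Let $B$ be a bipartite graph with at least six vertices and a perfect matching $M$. The following are equivalent.
\begin{enumerate}
\item $B$ is a brace.
\item $D(B,M)$ is strongly $2$-connected.
\item $B-X$ has a perfect matching for every quad $X$.
\item $|N(S)|\geq\min\{|S|+2,|V_2|\}$ for every non-empty $S\subseteq V_1$.
\end{enumerate}
\end{theorem}

By symmetry, iv) also holds with the colour classes exchanged.

\begin{theorem}[\cite{LR91,VY89}]\label{thm:tight}
A bipartite matching covered graph with a tight cut is Pfaffian if and only if both contractions of the cut are Pfaffian.
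\end{theorem}

Let $D$ be strongly connected. A \emph{bottleneck} of $D$ is a pair $(v,X)$, where $X$ is a non-empty set of vertices not containing $v$, such that all arcs entering $X$ have tail $v$, or all arcs leaving $X$ have head $v$. We write $D/X$ for the digraph obtained by identifying $X$ with $v$, and $D\langle X\rangle$ for the digraph obtained by identifying $V(D)\setminus X$ with $v$. To \emph{cut} $D$ at $(v,X)$ is to replace $D$ by these two digraphs.

\begin{lemma}\label{lem:bottleneck}
If $(v,X)$ is a bottleneck of $D$, then the splits of $D/X$ and $D\langle X\rangle$ are, up to parallel edges, the two contractions of a tight cut of the split of $D$. One shore of this cut consists of the vertices $x^+,x^-$ for $x\in X$ and one of $v^+,v^-$.
\end{lemma}

\begin{proof}
By symmetry, suppose that all arcs entering $X$ have tail $v$. Let $Y=\{x^+,x^-: x\in X\}\cup\{v^+\}$. Then $|Y\cap V_1|=|Y\cap V_2|+1$, and all neighbours of $Y\cap V_2$ lie in $Y$. So every perfect matching has exactly one edge leaving $Y$. Identifying $Y$ with $v^+$ gives the split of $D/X$, and identifying its complement with $v^-$ gives the split of $D\langle X\rangle$.
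\end{proof}

Fix a \emph{root} $s$ of $D$. A vertex $v$ \emph{dominates} $w$ if every directed $s$-$w$-path contains $v$. Domination is the ancestor relation of a tree $T$ with root $s$, and $T$ can be computed in linear time \cite{AHLT99,BGK08}. Let $T(v)$ be the set of vertices dominated by $v$, including $v$. For every arc $(x,y)$ with $y\neq s$, the parent of $y$ dominates $x$. Consequently,
\begin{equation}\label{eq:dom}
\text{arcs entering $T(v)$ have head $v$, and arcs entering $T(v)\setminus\{v\}$ have tail $v$.}
\end{equation}

For each non-leaf $v$ of $T$, we define the \emph{out-piece} $D_v$, with root $v$, as follows. Identify $V(D)\setminus T(v)$ with $v$, and identify $T(c)$ with $c$ for each child $c$ of $v$. A rooted digraph is \emph{out-flat} if, for any two distinct non-root vertices $y$ and $z$, some directed path from the root to $y$ avoids $z$. The notions \emph{in-piece} and \emph{in-flat} are obtained by reversing all arcs.

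\begin{lemma}\label{lem:pieces}
The out-pieces of $D$ arise from $D$ by repeatedly cutting at bottlenecks. They are out-flat, have at most $2n$ vertices and $m+n$ arcs in total, and can be computed in time $\OO(m)$.
\end{lemma}

\begin{proof}
Go through the non-leaves $v\neq s$ of $T$ from the bottom up. When we reach $v$, the set $T(c)$ has been identified with $c$ for each child $c$ of $v$. By \eqref{eq:dom}, $v$ and the set of its children form a bottleneck. Cutting there produces $D_v$ and identifies $T(v)$ with $v$ in the other part. What remains at the end is $D_s$.

Let $y$ and $z$ be distinct children of $v$. Some $s$-$y$-path of $D$ avoids $z$, and hence avoids all of $T(z)$. Its image in $D_v$ is a walk from $v$ to $y$ that avoids $z$. So $D_v$ is out-flat.

By \eqref{eq:dom}, the arcs of $D_v$ that end in a child $y$ are images of arcs $(x,y)$ of $D$, and here $x\in T(v)$. The image of $x$ is $v$ or the child of $v$ that dominates $x$. We find it in constant time during a traversal of $T$ that stores the current root path in an array. Each arc of $D$ is used in this way at most once.

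It remains to find the arcs $(c,v)$, of which there is at most one for each child $c$. Let $(x,y)$ be an arc with $x\in T(c)$. Either $y=s$ or the parent of $y$ dominates $x$. Hence $y\in T(v)\setminus\{v\}$ if and only if $y$ has greater depth in $T$ than $v$. So $(c,v)$ is present if and only if the least depth of a head of an arc with tail in $T(c)$ is at most the depth of $v$. All these minima are computed in one pass over $T$.
\end{proof}

One might expect that passing to in-pieces creates new dominators, so that the two directions have to alternate many times. This does not happen.

\begin{lemma}\label{lem:flat}
The in-pieces of an out-flat digraph are both in-flat and out-flat.
\end{lemma}

\begin{proof}
Let $D$ be out-flat with root $s$, and let $T'$ be the dominator tree of its reverse. The in-pieces are in-flat by Lemma~\ref{lem:pieces}. Consider the in-piece with root $u$, and distinct children $y,z$ of $u$ in $T'$. There is an $s$-$y$-path $P$ in $D$ that avoids $z$. By \eqref{eq:dom} for the reverse of $D$, all arcs leaving $T'(z)$ have tail $z$. As $y\notin T'(z)$, the path $P$ avoids $T'(z)$. Its image in the in-piece is a walk from $u$ to $y$ that avoids $z$.
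\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:braces}]
In the first round we compute the out-pieces of $D$. In the second round we compute their in-pieces. Let $D'$ be one of the resulting digraphs, with root $u$. In the third round we replace $D'$ by one digraph $D'_K$ for each strong component $K$ of $D'-u$, obtained by identifying all vertices outside $K$ with $u$.

The third round also consists of cuts at bottlenecks. Indeed, take the components in topological order. When we reach $K$, all earlier components have been identified with $u$, so all arcs entering $K$ have tail $u$. Each arc of $D'$ contributes to at most two of the digraphs $D'_K$. Hence all three rounds take linear time.

By Lemma~\ref{lem:flat}, $D'$ is out-flat and in-flat. So is $D'_K$, since walks map to walks. Therefore $D'_K-z$ is strongly connected for every $z\neq u$. The digraph $D'_K-u$ is strongly connected as well. So $D'_K$ is a directed $2$-cycle or is strongly $2$-connected, and in both cases its split is a brace. Lemma~\ref{lem:bottleneck} and Theorem~\ref{thm:tight} complete the proof.
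\end{proof}

\section{Trisectors in Pfaffian Braces}\label{sec:trisectors}

Throughout this section and the next, $B$ is a brace with at least six vertices. By Theorem~\ref{thm:brace} its minimum degree is at least three, and adding edges between its colour classes yields a brace again. The first three lemmas are essentially contained in \cite{McC04,RST99}. We include short proofs of the forms we need.

\begin{lemma}\label{lem:quad}
Let $X$ be a quad of $B$, and let $K$ be a component of $B-X$.
\begin{enumerate}
\item $K$ has a perfect matching.
\item If $B-X$ is disconnected, then every vertex of $X$ has a neighbour in $K$. Moreover, $B[K\cup\{a,b\}]$ has a perfect matching for all $a\in X\cap V_1$ and $b\in X\cap V_2$.
\item If $C_X\subseteq B$ and $U$ is a union of components of $B-X$, then $B[U\cup X]$ is a brace and is conformal in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part i) follows from Theorem~\ref{thm:brace}.

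For ii), let $S\subseteq K\cap V_1$ be non-empty. Another component contains a vertex of $V_2$, so $|N(S)|\geq|S|+2$. Taking $S=K\cap V_1$ shows that both vertices of $X\cap V_2$ have a neighbour in $K$, and the same holds for $X\cap V_1$. In general, $S$ has at least $|S|+1$ neighbours in $K\cup\{b\}$. Since $a$ has a neighbour in $K$, Hall's condition holds in $B[K\cup\{a,b\}]$.

For iii), let $H=B[U\cup X]$ and $R=V(B)\setminus V(H)$. By i), $H$ is conformal, and $R$ has the same number $r$ of vertices in both classes. We may assume that $U\neq\emptyset$. Let $S\subseteq V(H)\cap V_1$ be non-empty. We claim that $|N_H(S)|\geq\min\{|S|+2,|V_2|-r\}$. If $S\cap X=\emptyset$, this holds since $N_H(S)=N_B(S)$. Otherwise $X\cap V_2\subseteq N_H(S)$, and so all neighbours of $S\cup(R\cap V_1)$ lie in $N_H(S)\cup(R\cap V_2)$. Theorem~\ref{thm:brace} applied to $S\cup(R\cap V_1)$ now gives the claim. Hence $H$ is a brace.
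\end{proof}

\begin{lemma}\label{lem:sum}
Let $(A,A')$ be a separation of $B$ such that $X=A\cap A'$ is a quad with $C_X\subseteq B$. If $B[A]$ and $B[A']$ are Pfaffian, then so is $B$.
\end{lemma}

\begin{proof}
Let $M$ consist of a perfect matching of $C_X$ and one of $B-X$. Then $D(B,M)$ is the union of two noneven digraphs that share exactly a directed $2$-cycle, say on $x$ and $y$. Choose odd labellings of both. After passing to an equivalent labelling in one of them, they agree on $(x,y)$, and hence on $(y,x)$.

In either digraph, each $x$-$y$-path has the parity of $(x,y)$, and each $y$-$x$-path has the parity of $(y,x)$. A directed cycle that lies in neither digraph consists of one path of each kind. So it is odd.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $B$ be Pfaffian.
\begin{enumerate}
\item No two vertices of $B$ have three common neighbours.
\item If $X$ is a trisector, then $B\cup C_X$ is Pfaffian.
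\item If $X$ is a trisector, then no vertex outside $X$ has two neighbours in $X$, and every component of $B-X$ has at least four vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a Pfaffian signing. Every $4$-cycle of $B$ is conformal, so its signs have product $-1$. The three $4$-cycles of a $K_{2,3}$ use every edge twice, so they cannot all have product $-1$. This proves i).

For ii), it suffices to add a single missing edge $ab$ of $C_X$. Let $a',b'$ be the other two vertices of $X$. We claim that every conformal cycle $Z$ of $B-a-b$ is conformal in $B$. Then all perfect matchings of $B-a-b$ have the same sign, and a suitable sign for $ab$ gives a Pfaffian signing of $B+ab$.

Let $M$ be a perfect matching of $B-a-b$ that contains a perfect matching of $Z$. Every component of $B-X$ has equally many vertices of both colours. So $M$ matches $a'$ and $b'$ to each other or into a single component $K_0$. If $Z$ avoids $a'$ and $b'$, it meets only one component. Otherwise it meets at most two, and one of them is $K_0$ if $K_0$ exists. In both cases there is a component $K$ that is disjoint from $Z$ and is left by no edge of $M$. Replace the edges of $M$ in $K$ by a perfect matching of $B[K\cup\{a,b\}]$, which exists by Lemma~\ref{lem:quad}. This proves the claim.

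The first statement of iii) follows by applying i) to the Pfaffian brace $B\cup C_X$. So every vertex of a component has at least two neighbours in that component, which gives the second statement.
\end{proof}

The next lemma is the reason why trisectors can be found in a tree decomposition that was computed without regard to them.

\begin{lemma}\label{lem:nocross}
Let $B$ be Pfaffian and let $X$ be a trisector. Let $(A,A')$ be a separation of order at most four whose interiors both have at least three vertices. Then $X\subseteq A$ or $X\subseteq A'$, and $A\cap A'$ meets at most one component of $B-X$.
\end{lemma}

\begin{proof}
We first show the following.
\begin{quote}
$(*)$ If $Y$ is a non-empty subset of a component $K$ of $B-X$ and $|N(Y)|\leq3$, then $|Y|=1$ and $|N(Y)\cap K|\geq2$.
\end{quote}
Let $Y_i=Y\cap V_i$. Another component contains both colours, so $|N(Y_i)|\geq|Y_i|+2$ whenever $Y_i\neq\emptyset$. If both $Y_i$ are non-empty, then $|N(Y)|\geq|N(Y_1)|+|N(Y_2)|-|Y|\geq4$. So $Y$ lies in one colour class, and $|Y|+2\leq3$. The vertex of $Y$ has at least three neighbours, and by Lemma~\ref{lem:fill} at most one of them is in $X$. This proves $(*)$.

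Let $S=A\cap A'$, and suppose that $X$ meets both interiors. By Lemma~\ref{lem:quad}, every component of $B-X$ then contains a vertex of $S$. There are at least three components and $|S|\leq4$. Hence $|S\cap(K\cup X)|\leq2$ for every component $K$, and at most one component contains two vertices of $S$.

Assume first that each interior contains two vertices of $X$. Take a component $K$ with $|K\cap S|=1$. The set $K\setminus A'$ has at most three neighbours, and at most one of them lies in $K$. By $(*)$ it is empty, and so is $K\setminus A$. Thus $|K|=1$, a contradiction.

So we may assume that $X\setminus A'=\{a\}$. For every component $K$, the neighbours of $K\setminus A'$ lie in $\{a\}\cup(S\cap(K\cup X))$, which has at most three elements. By $(*)$, the set $K\setminus A'$ has at most one vertex, and it is empty unless $|K\cap S|=2$. Hence $|A\setminus A'|\leq2$, again a contradiction.

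We may therefore assume that $X\subseteq A$. Suppose that $S$ meets two components. For every component $K$, the neighbours of $K\setminus A$ lie in $S\cap(K\cup X)$, which now has at most three elements. By $(*)$, the set $K\setminus A$ has at most one vertex, and it is empty unless $|K\cap S|\geq2$. The latter holds for at most two components. So $|A'\setminus A|\leq2$, a final contradiction.
\end{proof}

A set $\X$ of trisectors is \emph{nested} if, for all $X,Y\in\X$, the set $Y$ meets at most one component of $B-X$. For any set $\X$ of quads, let $B_\X$ be the union of $B$ and the cycles $C_X$ with $X\in\X$.

\begin{corollary}\label{cor:nested}
If $B$ is Pfaffian and $\X$ is the set of all its trisectors, then $\X$ is nested and $B_\X$ is a Pfaffian brace.
\end{corollary}

\begin{proof}
For $Y\in\X$, apply Lemma~\ref{lem:nocross} to a separation that separates one component of $B-Y$ from the others. Its interiors are large enough by Lemma~\ref{lem:fill}. So $\X$ is nested. Consequently, adding one of the cycles $C_Y$ does not change the components of $B-X$ for any $X\in\X$. We can thus add the cycles one at a time, using Lemma~\ref{lem:fill} in each step.
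\end{proof}

\section{Recognising Pfaffian Braces}\label{sec:recognise}

We now prove Proposition~\ref{prop:pfaffian}. We list the trisectors, cut the brace along all of them at once, and test the parts for planarity. Each of the first two steps uses one lean tree decomposition.

Let $(T,\beta)$ be a tree decomposition of a graph. Every edge $tt'$ of $T$ induces a separation, whose separator is the \emph{adhesion set} $\beta(t)\cap\beta(t')$. The \emph{torso} $G_t$ is the graph induced by the bag $\beta(t)$, with the adhesion sets at $t$ turned into cliques. \emph{Contracting} an edge of $T$ replaces its two bags by their union.

For a connected set $K$, the nodes whose bags meet $K$ form a subtree of $T$. We shall use the Helly property of subtrees as follows. If a trisector $X$ of $B$ lies in some bag, then by Lemma~\ref{lem:quad} every component of $B-X$ meets a bag that contains $X$.

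Korhonen \cite{Kor25} computes a $k$-lean tree decomposition of any graph in time $k^{\OO(k^2)}n+\OO(m)$. In a $5$-lean decomposition, the adhesion sets have size at most four, and any two $5$-subsets of one bag are linked by five disjoint paths. So his theorem has the following consequence.

\begin{theorem}[\cite{Kor25}]\label{thm:lean}
Given a graph, one can compute in time $\OO(n+m)$ a tree decomposition $(T,\beta)$ with adhesion sets of size at most four and the following property. For every node $t$ and every separation $(A,A')$ of order at most four, one of $A\cap\beta(t)$ and $A'\cap\beta(t)$ has at most four vertices.
\end{theorem}

The total size of the bags is linear, and so is the total size of the torsos. To construct the torsos, root $T$ and assign each edge of the graph to the highest bag that contains both its ends. In every other such bag, both ends lie in an adhesion set. Below we compare tuples of bounded length by radix sort, which takes linear time.

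\begin{lemma}\label{lem:list}
Given a brace $B$ with at least $16$ vertices, one can compute in time $\OO(m)$ a list of trisectors of $B$ that contains all of them if $B$ is Pfaffian.
\end{lemma}

\begin{proof}
Let $(T_0,\beta_0)$ be the decomposition of $B$ from Theorem~\ref{thm:lean}. Call an edge of $T_0$ \emph{thin} if one interior of its separation has at most two vertices, and direct it away from that side. All edges on the small side of a thin edge are also thin and are directed towards it. Let $(T,\beta)$ be obtained by contracting all thin edges. Each new bag has the form
\[
\beta(t)=\beta_0(t)\cup Z_t,
\]
where $t$ is a node of $T_0$, and $Z_t$ is the union of the small interiors of the thin edges directed to $t$. A vertex of $Z_t$ has at most one neighbour outside $\beta_0(t)$, so it has at least two in $\beta_0(t)$.

\smallskip\noindent\textbf{The algorithm.}
Call $Y\subseteq\beta(t)$ an \emph{island} of $t$ if $Y$ is connected in the torso $G_t$ of $(T,\beta)$, has at most $60$ vertices, and its neighbourhood in $G_t$ is a quad. The vertices of an island have degree at most $63$ in $G_t$. So each vertex of $G_t$ lies in a bounded number of islands, and these can be found by a local search in constant time.

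We record all pairs $(t,X)$ where $X$ is a quad that is an adhesion set at $t$ or the neighbourhood of an island of $t$. For a recorded pair, let $c(t,X)$ be the number of islands of $t$ with neighbourhood $X$, increased by one if these islands do not cover $\beta(t)\setminus X$. We output all quads $X$ for which the sum of $c(t,X)$ over the recorded pairs is at least three. All this takes linear time.

\smallskip\noindent\textbf{Only trisectors are output.}
Let $X$ be a quad. An island of $t$ with neighbourhood $X$ is a component of $G_t-X$. So $c(t,X)$ is at most the number of components of $G_t-X$.

If a path of $B$ has both ends in $\beta(t)$, then its vertices in $\beta(t)$ form a path of $G_t$. Hence each component of $B-X$ meets at most one component of $G_t-X$. It also meets at most one bag that contains $X$, since all adhesion sets between two such bags equal $X$. Therefore the sum is at most the number of components of $B-X$.

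\smallskip\noindent\textbf{All trisectors are output if $B$ is Pfaffian.}
Let $X$ be a trisector. Lemma~\ref{lem:nocross} applies to the separation of every edge of $T$. So we can direct each edge towards a side that contains $X$, and the bag of a sink contains $X$.

Let $t$ be any node with $X\subseteq\beta(t)$. By Lemma~\ref{lem:nocross}, no edge of $G_t$ joins two different components of $B-X$. Together with the remark on paths above and Lemma~\ref{lem:quad}, this shows that the components of $G_t-X$ are the non-empty sets $K\cap\beta(t)$, where $K$ is a component of $B-X$, and that each of them has neighbourhood $X$ in $G_t$.

By Theorem~\ref{thm:lean}, all components $K$ but at most one satisfy $|K\cap\beta_0(t)|\leq4$. For such a $K$, every vertex of $K\cap Z_t$ has two neighbours in $(K\cap\beta_0(t))\cup X$, a set of at most eight vertices. By Lemma~\ref{lem:fill} there are at most $2\binom82=56$ such vertices. Thus $|K\cap\beta(t)|\leq60$. So all components of $G_t-X$ but at most one are islands.

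If several bags contain $X$, then $X$ is an adhesion set at each of them. If only $\beta(t)$ contains $X$, then $\beta(t)$ meets all components of $B-X$, and so $X$ is the neighbourhood of an island of $t$. In both cases every pair $(t,X)$ with $X\subseteq\beta(t)$ is recorded, and $c(t,X)$ is the number of components of $B-X$ that meet $\beta(t)$. Every component meets one of these bags, so the sum is at least three.
\end{proof}

Let $\X$ be a set of trisectors. An \emph{$\X$-decomposition} is a tree decomposition of $B_\X$ all of whose adhesion sets belong to $\X$. It is \emph{complete} if there is no $X\in\X$ such that some bag meets two components of $B-X$.

\begin{lemma}\label{lem:display}
Given $B$ and a set $\X$ of trisectors, one can compute an $\X$-decomposition in time $\OO(m+|\X|)$. It is complete if $\X$ is nested.
\end{lemma}

\begin{proof}
Let $B^+$ be obtained from $B$ by turning each $X\in\X$ into a clique. Apply Theorem~\ref{thm:lean} to $B^+$, and call the result $(T,\beta)$. Contract every edge of $T$ whose adhesion set is not in $\X$. This gives an $\X$-decomposition.

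Suppose that $\X$ is nested, and let $X\in\X$. Then $B^+-X$ and $B-X$ have the same components. Let $K,K'$ be two of them. Let $T_K$ and $T_{K'}$ be the subtrees of $T$ whose bags meet $K$ and $K'$, and let $T_X$ be the subtree whose bags contain $X$. As $X$ is a clique, $T_X$ is not empty, and so it meets both $T_K$ and $T_{K'}$.

No node lies in all three subtrees. Otherwise a separation with separator $X$ would have five vertices of its bag on each side, contrary to Theorem~\ref{thm:lean}. By the Helly property, $T_K$ and $T_{K'}$ are disjoint. The shortest path between them lies in $T_X$. Its edges have adhesion set $X$ and are not contracted. So no bag of the result meets both $K$ and $K'$.
\end{proof}

We call an $\X$-decomposition \emph{planar} if each of its bags induces a planar subgraph of $B_\X$.

\begin{lemma}\label{lem:planar}
Let $\X$ be a set of trisectors of $B$.
\begin{enumerate}
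\item If there is a planar $\X$-decomposition, then $B$ is Pfaffian.
\item If $B$ is Pfaffian and not the Heawood graph, and $\X$ contains all its trisectors, then every complete $\X$-decomposition is planar.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:quad}, cutting the brace $B_\X$ along an edge of an $\X$-decomposition yields two braces that are conformal in it. Both inherit a tree decomposition whose adhesion sets span $4$-cycles. Induction on the number of tree edges, with Lemma~\ref{lem:sum}, shows that $B_\X$ is Pfaffian if all bags induce planar graphs. Then so is its spanning subgraph $B$. This proves i).

For ii), recall from Corollary~\ref{cor:nested} that $B_\X$ is Pfaffian. By the same induction, every bag induces a Pfaffian brace $H$ in $B_\X$. Suppose that $H$ is not planar. Either $H=B$ or $H$ contains a $4$-cycle, so $H$ is not the Heawood graph. By Theorem~\ref{thm:rst}, $H$ has a trisector $Y$.

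Let $X$ be an adhesion set at this bag, so that $C_X\subseteq H$. If $X$ met two components of $H-Y$, then $Y$ would contain two opposite vertices of $C_X$, and a vertex outside $Y$ would be adjacent to both. This is excluded by Lemma~\ref{lem:fill}, applied to $H$. A path can only leave the bag and return to it through two vertices of one adhesion set. So distinct components of $H-Y$ are not joined by any path of $B_\X-Y$, nor by any path of $B-Y$. Thus $Y\in\X$, and the bag meets several components of $B-Y$. This contradicts completeness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pfaffian}]
Braces with fewer than $16$ vertices are handled by brute force. For a larger brace $B$, compute the list $\X$ of Lemma~\ref{lem:list}, which has size $\OO(m)$. Then compute the $\X$-decomposition of Lemma~\ref{lem:display}, and accept if it is planar. The graphs induced by the bags have total size $\OO(m)$, so this can be tested in linear time \cite{HT74}.

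If we accept, then $B$ is Pfaffian by Lemma~\ref{lem:planar}. Conversely, let $B$ be Pfaffian. Then $\X$ contains all trisectors, and it is nested by Corollary~\ref{cor:nested}. So the decomposition is complete, and we accept by Lemma~\ref{lem:planar}.
\end{proof}

\section{Odd Labellings of Strongly Connected Digraphs}\label{sec:labellings}

An odd labelling could be assembled from labellings of the planar parts. It is simpler to compute the only possible candidate directly.

Let $D$ be strongly connected and without loops. Choose a spanning out-tree $T^+$ and a spanning in-tree $T^-$ with a common root $s$. For an arc $e=(u,v)$, let $z(e)$ be the first vertex on the path from $v$ to $s$ in $T^-$ that lies on the path from $s$ to $u$ in $T^+$. Following $e$, then $T^-$ up to $z(e)$, and then $T^+$ back to $u$ traces a directed cycle $C_e$.

For $u\neq s$, let $e_u$ be the arc of $T^-$ with tail $u$. The vertex $z(e_u)$ is closer to $s$ in $T^-$ than $u$ is. So we may define, with values in $\mathbb{Z}_2$,
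\[
q(s)=0,\qquad q(u)=1+q(z(e_u)),\qquad \sigma^*(e)=1+q(v)+q(z(e))\quad\text{for }e=(u,v).
\]

\begin{lemma}\label{lem:candidate}
Every odd labelling $\sigma$ of $D$ is equivalent to $\sigma^*$.
\end{lemma}

\begin{proof}
After passing to an equivalent labelling, we may assume that $\sigma$ vanishes on $T^+$. Let $q'(u)$ be the sum of $\sigma$ along the path from $u$ to $s$ in $T^-$. Since $C_e$ is odd,
\[
\sigma(e)+q'(v)+q'(z(e))=1\qquad\text{for every arc }e=(u,v).
\]
For $e=e_u$ we have $\sigma(e)+q'(v)=q'(u)$, and so $q'(u)=1+q'(z(e_u))$. By induction, $q'=q$. The displayed equation now says that $\sigma=\sigma^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:labelling}]
By Lemma~\ref{lem:candidate}, it suffices to compute all vertices $z(e)$ in linear time. Fix $T^-$ arbitrarily, and let $T^+$ be the tree of a depth-first search from $s$.

Consider the moment just before the search finishes a vertex $u$. The discovered vertices that are not yet finished are exactly those on the path from $s$ to $u$ in $T^+$. Moreover, all out-neighbours of $u$ and of the finished vertices have been discovered. Hence, for every arc $e=(u,v)$, the vertex $z(e)$ is the first unfinished vertex on the path from $v$ to $s$ in $T^-$.

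So we unite the set of each vertex with the set of its parent in $T^-$ as soon as the vertex is finished, and we obtain each $z(e)$ by one find operation. The union tree $T^-$ is known in advance. The algorithm of Gabow and Tarjan \cite{GT85} therefore performs all these operations in time $\OO(n+m)$.
\end{proof}

\section{An Algorithm for Two Disjoint Alternating Paths}\label{sec:paths}

To prove Theorem~\ref{thm:paths}, we attach the gadget of \cite{GW21} to the terminals and test a single brace. A \emph{bisubdivision} of a graph is obtained by replacing its edges with paths of odd length. Little \cite{Lit75} proved that a bipartite graph with a perfect matching is Pfaffian if and only if it has no conformal bisubdivision of $K_{3,3}$. With this, the key result of \cite{GW21} takes the following form.

\begin{theorem}[\cite{GW21}]\label{thm:gw}
In a brace that is not Pfaffian, every $4$-cycle is a subgraph of a conformal bisubdivision of $K_{3,3}$.
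\end{theorem}

Call two disjoint edges $e,f$ \emph{linked} if there are perfect matchings $M_1\supseteq\{e,f\}$ and $M_2$ such that one cycle of the symmetric difference $M_1\triangle M_2$ contains both. Let $e=s_1t_2$ and $f=s_2t_1$. Deleting $e$ and $f$ from such a cycle leaves two odd paths, each joining an end of $e$ to an end of $f$. These paths form a linkage with conformal union. Conversely, such a linkage forms a conformal cycle with $e$ and $f$. So a conformal linkage exists if and only if $e$ and $f$ are linked.

\begin{lemma}\label{lem:linked}
Let $e,f$ be disjoint edges of a bipartite matching covered graph $B$. Let $Y$ be a shore of a tight cut that contains at most one of their four ends. Then $e$ and $f$ are linked in $B$ if and only if they are linked after identifying $Y$ into a single vertex.
\end{lemma}

\begin{proof}
Each perfect matching of $B$ has exactly one edge in the cut, so it yields a perfect matching of the contraction. A cycle of $M_1\triangle M_2$ through $e$ and $f$ has at most two edges in the cut. So it yields a cycle of the new symmetric difference through $e$ and $f$.

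Conversely, every edge of the cut lies in a perfect matching of $B$. Hence any two perfect matchings of the contraction extend to perfect matchings of $B$. If they use different edges of the cut, then the symmetric difference of the extensions joins these two edges by a path in $Y$. So every cycle of the symmetric difference lifts to $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
If a conformal linkage exists, then $B-\{s_1,s_2,t_1,t_2\}$ has a perfect matching. Starting from the given matching, we find one, or see that there is none, by a bounded number of augmenting path searches. Add the edges $e=s_1t_2$ and $f=s_2t_1$ to this matching, and to $B$ if they are missing. Let $D$ be the digraph of the resulting perfect matching, and let $p,q$ be the vertices of $e$ and $f$.

An arc between two strong components corresponds to an edge that lies in no perfect matching. So we answer no unless $p$ and $q$ lie in the same strong component, and in that case we replace $D$ by this component.

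Add a new vertex $z$ together with the arcs $(z,p),(p,z),(z,q),(q,z)$, and take $z$ as the root. Compute the out-piece with root $z$, and then its in-piece with root $z$. Call the result $D^*$. The vertices $p$ and $q$ are children of $z$ in both dominator trees. So $D^*$ is obtained by operations of the form $D/X$ at bottlenecks $(v,X)$ with $v\neq z$ and $p,q,z\notin X$. In particular, $p$ and $q$ are still the only neighbours of $z$.

The same operations turn $D$ into $D^*-z$. Hence $D^*-z$ is strongly connected. By Lemmas~\ref{lem:bottleneck} and~\ref{lem:linked}, the edges $e,f$ are linked in $B$ if and only if they are linked in the split of $D^*-z$. By Lemma~\ref{lem:flat}, $D^*$ is strongly $2$-connected, so its split $J$ is a brace. We keep the names of the terminals for their images in $J$. Then $z^+$ has the neighbours $z^-,t_1,t_2$, and $z^-$ has the neighbours $z^+,s_1,s_2$.

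We claim that $J-z^+-z^-$ has a conformal linkage if and only if $J$ is not Pfaffian. Such a linkage, together with $e$, $f$, and the five edges at $z^+$ and $z^-$, forms a conformal bisubdivision of $K_{3,3}$ in $J$. Conversely, let $J$ be non-Pfaffian. By Theorem~\ref{thm:gw}, the $4$-cycle $z^+z^-s_1t_2$ lies in a conformal bisubdivision of $K_{3,3}$, and its four vertices are branch vertices. Delete the edges of the $4$-cycle, as well as the edges and inner vertices of the path between the two other branch vertices. What remains is a conformal subgraph consisting of two disjoint paths, one from $z^+$ to $s_1$ and one from $z^-$ to $t_2$. These must start with the edges $z^+t_1$ and $z^-s_2$. Deleting $z^+$ and $z^-$ gives the linkage.

So Proposition~\ref{prop:pfaffian}, applied to $J$, decides the first problem in linear time.

For $2$-MLP, there are at most $d$ matchings $F$ that cover the terminals and have a terminal on every edge. Let $U_F$ be the set of non-terminal vertices covered by $F$. There is a solution whose perfect matching contains $F$ if and only if $B-U_F$ has a conformal linkage. The given perfect matching, restricted to $B-U_F$, misses at most four vertices. So the algorithm above decides this in time $\OO(m)$ for each $F$.
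\end{proof}

\section{Even Cycles in Logarithmic Space}\label{sec:nl}

Our algorithm uses only three rounds of contractions, and a complete decomposition along trisectors can be described without reference to a tree. This is all that is needed for Theorem~\ref{thm:nl}.

\begin{proof}[Proof of Theorem~\ref{thm:nl}]
For hardness, we reduce from deciding whether an acyclic digraph has an $s$-$t$-path. Subdivide every arc once, and add a path of length two from $t$ to $s$. The result has an even directed cycle if and only if $t$ was reachable from $s$.

Since $\NL$ is closed under complement \cite{Imm88,Sze88}, it suffices to decide the problem in logarithmic space with an oracle for directed reachability. Functions that are computable in this way are closed under composition. They include strong components, dominator trees, and the pieces of Section~\ref{sec:braces}. So we can compute all braces. They also include shortest path trees $T^+$ and $T^-$. Given these trees, we obtain $z(e)$, $q$, and $\sigma^*$, and test equivalence to $\sigma^*$, by following pointers and counting modulo two. As in the proof of Theorem~\ref{thm:main}, it remains to test whether a brace $B$ with at least $16$ vertices is Pfaffian.

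Compute the set $\X$ of all trisectors of $B$, and reject if it is not nested. This is correct by Corollary~\ref{cor:nested}. Otherwise there is a complete $\X$-decomposition by Lemma~\ref{lem:display}. By Lemma~\ref{lem:planar}, it is planar if and only if $B$ is Pfaffian.

Call a vertex set \emph{inseparable} if it meets at most one component of $B-X$ for each $X\in\X$. Every bag is inseparable. Conversely, an inseparable set lies on one side of each edge of the decomposition, and hence in a bag. An inseparable set $Z$ of five vertices lies in exactly one bag, and this bag is
\[
\{u\in V(B) : Z\cup\{u\}\text{ is inseparable}\}.
\]
So we can enumerate all bags with at least five vertices, and the other bags are trivially planar. Planarity testing lies in $\NL$ \cite{AM04}, which completes the proof.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Once a perfect matching is known, Pfaffian bipartite graphs can be recognised as fast as planar graphs. The Two Paths Theorem of \cite{GW21} then yields a linear time test for conformal linkages. Since the braces are also available in linear time, the same speed-up applies to the first step of any algorithm that begins with the tight cut decomposition of a bipartite graph.

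Our results have limits. They concern two paths and bipartite graphs only. For $2$-MLP itself, the running time is linear only if the terminals have bounded degree. The constants hidden in Theorem~\ref{thm:lean} and in the local search of Lemma~\ref{lem:list} are also very large, whereas the algorithms of Sections~\ref{sec:braces} and~\ref{sec:labellings} are simple.

\subsection{Finding an Even Cycle}

Theorem~\ref{thm:main} decides whether an even cycle exists, but it does not produce one. We can find one in time $\OO(nm\log n)$ as follows. Split the arcs leaving a vertex into two halves. An even cycle avoids one of the halves, so we may delete one half while keeping an even cycle, and the decision algorithm tells us which. After $\OO(n\log n)$ such steps, every vertex has out-degree at most one. The remaining directed cycles are disjoint and can be inspected directly.

We do not know how to find an even cycle, or a conformal bisubdivision of $K_{3,3}$, in linear time. This would be the matching theoretic counterpart of extracting a Kuratowski subgraph from a planarity test.

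\end{document}
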